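# Lagrangian Mean Curvature Flows in Flat Tori through Singularities

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that every Lagrangian submanifold of a flat torus $T^{2n}$ that is Hamiltonian isotopic to a flat one generates a Brakke flow that stays Lagrangian for all time and retains its homology class. No convexity, symmetry or smallness is assumed. If the Lagrangian angle omits the value $\pi$, in particular in the almost calibrated case, the flow is smooth again after a finite time and converges smoothly to the flat Lagrangian. The proof produces special Lagrangian translating solitons from Bridgeland stability conditions on toric degenerations.

## 1 Introduction

On an oriented Lagrangian submanifold of a Calabi–Yau manifold, the holomorphic volume form restricts to $\Omega=e^{i\theta}\,d\mathrm{vol}$, and the mean curvature is $J\nabla\theta$. Thomas and Yau [29] proposed to find special Lagrangians by running the mean curvature flow from an almost calibrated Lagrangian, that is, one on which $\theta$ varies by less than $\pi$. Joyce [13] refined this proposal to a program in which the flow is continued through its singularities.

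For flat tori, the basic result is due to Smoczyk and Wang [26].

**Theorem 1.1** *A Lagrangian graph in $T^{2n}$ with convex potential flows smoothly for all time and tends to a flat Lagrangian.*

Convexity has since been weakened, for compact or entire Lagrangians, in [8], [30] and [15]. All of these results confine the Gauss map to a region in which singularities cannot form. In general they do form: Neves [22] found them in every Hamiltonian isotopy class of surfaces, and almost calibrated examples appear in [27].

The problem is therefore to continue the flow while keeping it Lagrangian, and the standard weak theories do not do this. Ilmanen's construction [12] ignores the Lagrangian condition. Minimizing among Lagrangians can produce cone points that are not minimal [24]. The gradient graph of a viscosity solution of the special Lagrangian equation need not be minimal either [20]. To my knowledge, for $n\ge2$ Lagrangian continuations have been constructed only under symmetry, as in [19], or from prescribed singularity models, as in [4].

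**Definition 1.1** *A Lagrangian Brakke flow starting at $\Sigma$ consists of an integral Brakke flow $(\mu_t)_{t\ge0}$ and integral Lagrangian cycles $T_t$, continuous in the flat norm, with $\|T_t\|\le\mu_t$, $T_0=\Sigma$ and $\mu_0=\|\Sigma\|$. We require that for almost every $t$, the varifold of $\mu_t$ and the current $T_t$ come from one oriented varifold, whose planes are Lagrangian and have $e^{i\theta}$ in the range of $e^{i\theta}$ on $\Sigma$.*

The cycles prevent the flow from vanishing. The last condition is the maximum principle for the angle.

**Theorem A** *Let $\Sigma\subset T^{2n}$ be Hamiltonian isotopic to a flat Lagrangian torus $\Sigma_\infty$, and normalize $\Omega$ to be positive on $\Sigma_\infty$.*

1. *There is a Lagrangian Brakke flow starting at $\Sigma$ and defined for all time. It equals the smooth flow up to the first singular time.*
2. *As $t\to\infty$, it subconverges to finite sums of translates of $\Sigma_\infty$.*
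3. *If $*\mathrm{Re}\,\Omega>-1$ on $\Sigma$, the flow is smooth for all large $t$ and converges smoothly to $\Sigma_\infty$.*

Every Lagrangian graph in $T^{2n}$ is covered by parts 1 and 2. Every almost calibrated $\Sigma$ satisfies the condition in part 3. Thus the convergence predicted by Thomas and Yau holds for these isotopy classes in all dimensions, once singular times are allowed.

We use elliptic regularization [12], which replaces the flow by a translating soliton in one more dimension. A Lagrangian translator is special Lagrangian for a volume form with an exponential factor (see [28]), so the heart of the matter is an existence theorem for special Lagrangians. Let $X=T^*T^n=\mathbb C^n/\Lambda$, where $\Lambda\subset\mathbb R^n$ is a lattice. Put $N=n+1$, and let $z_N=x_N+iy_N$ and $\hat\Omega=\Omega\wedge dz_N$ on $X\times\mathbb C$.

**Theorem B** *There is $K=K(n)$ with the following property. Let $\Sigma\subset X$ be the graph of $du_0$, where $u_0\in C^\infty(T^n)$, and let $0<\kappa<1$. For every small $\varepsilon>0$ there is a locally integral Lagrangian cycle $S$ in $X\times\mathbb C$ such that:*

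1. *$S=\Sigma\times\{y_N=-K\varepsilon\}$ in $\{x_N<0\}$, and $|y_N|\le(K+1)\varepsilon$ on $S$;*
2. *$e^{-z_N/\varepsilon}\hat\Omega$ is positive on $S$ in the region $\{\kappa\varepsilon<x_N<\varepsilon^{-2}\}$;*
3. *over that region, $\int e^{-x_N/\varepsilon}\,d\|S\|\le\varepsilon(\mathrm{Area}(\Sigma)+\varepsilon)$, while $\|S\|(\{0\le x_N\le\kappa\varepsilon\})\le C(u_0,\kappa)\,\varepsilon$.*

The proof of Theorem B is algebraic. Piecewise linear potentials on a lattice of mesh $h$ are line bundles on a toric degeneration, and complexes of sheaves there define polyhedral Lagrangian cycles. The special fibre carries a stability condition by the recent preprints [16] and [17], which build on [18]. In §3 we show that stability becomes local in phase space as $h\to0$. This lets us deform it to a nonconstant volume form. In §4 we show that objects of asymptotically constant phase converge to special Lagrangians. In §5 a single Harder–Narasimhan truncation between a subsolution and a supersolution produces $S$.

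The cycles are a variant of the coherent–constructible correspondence [9]. The view of semistable reduction as a non-Archimedean Hermitian–Yang–Mills equation comes from the program of Haiden, Katzarkov, Kontsevich and Pandit. The cutting arguments are in the spirit of controlled algebra.

## 2 Preliminary

### Stability conditions

We follow [7], but measure phases in radians. If $E$ has Harder–Narasimhan factors $E_l$ of phases $\phi_l$, put
$$M(E)=\sum|Z(E_l)|,\qquad d_\psi(E)=\sum|Z(E_l)|\operatorname{sn}(\phi_l-\psi),$$
where $\operatorname{sn}=\sin$ on $[0,\pi]$ and $\operatorname{sn}=0$ elsewhere. Then $d_\psi(E)$ is the value of $\mathrm{Im}(e^{-i\psi}Z)$ on the cohomology of $E$ in the heart $\mathcal P(\psi,\psi+\pi]$. Hence $d_\psi$ is subadditive on triangles, and
$$\int d_\psi\,d\psi=2M,\qquad \sum_l(-1)^ld_{\psi+l\pi}=\mathrm{Im}(e^{-i\psi}Z).\tag{2.1}$$
In particular the mass $M$ is subadditive. A morphism changes the function $\psi\mapsto d_\psi$ by at most four times the mass of its cone, both uniformly and in $L^1$.

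**Theorem 2.1** ([16], [17]) *Let $\mathbb P$ be a complex projective space with hyperplane class $\mathsf H$. For arbitrarily large integers $a$ there is a stability condition on $D^b(\mathbb P)$ with $Z=-\int e^{-ia\mathsf H}\mathrm{ch}$ such that:*

1. *Skyscraper sheaves are stable of phase $\pi$.*
2. *Semistable objects satisfy $a^l|\int\mathsf H^l\,\mathrm{ch}|\le C|Z|$ for all $l$, with $C$ independent of $a$. Tensoring by $\mathcal O(\pm1)$ changes phases by an amount that tends to zero as $a\to\infty$.*
3. *Every stability condition in the same component satisfies $\dim\mathrm{Hom}(E',E)\le C_{E'}M(E)$ and has semistable reduction: a semistable object over the fraction field of a discrete valuation ring extends, after a finite base change, with semistable special fibre.*

Part 2 is read off from the construction in [16]. Semistability is tested on a power of an elliptic curve. There the condition with complex parameter $k^2w$ is induced from the one with parameter $w$ by multiplication by $k$, and tensoring by $\mathcal O(1)$ translates the parameter. So part 2 is the support property, together with continuity, at one fixed parameter. Part 3 is contained in Theorems 1.1 and 1.3 of [17], with base change understood as in [3].

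By part 2, the value $-\chi(E(-ia))$ of the Hilbert polynomial differs from $Z(E)$ by $O(1/a)|Z(E)|$ on semistable objects. By Bridgeland's deformation theorem we may take it as the central charge. The bound on twists and part 3 persist. By part 1, bounds on phases and bounds on cohomological degrees are equivalent, uniformly in $a$. Part 3 and Beilinson's resolution give
$$M(E)\asymp\sum_{s=0}^{\dim\mathbb P}\dim H^*(E(s)).\tag{2.2}$$

### Toric degenerations

The hyperplanes $v_k\in\mathbb Z$ and $v_k\pm v_l\in2\mathbb Z$ cut $\mathbb R^N$ into unimodular simplices. There is a strictly convex integral piecewise linear function $q$ on this triangulation such that $q-\frac b2|v|^2$ is $2\mathbb Z^N$-periodic, for some integer $b>0$. It is obtained by summing the interpolants of $v_k^2$ and $(v_k\pm v_l)^2$.

Put $\Gamma_0=40N\,\mathbb Z^N$. A *capped* decomposition agrees with the triangulation between two levels $v_N\in40N\mathbb Z$, and consists of vertical half-infinite prisms outside them. We extend $q$ over the prisms with slope $bv_N\pm C$, where $v_N$ is the level of the cap, so that it remains strictly convex.

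Either decomposition defines a smooth toric variety with a function $\varpi$. The special fibre $\{\varpi=0\}$ is reduced, with one projective component $D_v$ for each vertex $v$. The torus $\mathbb G=(\mathbb C^*)^N$ acts and fixes $\varpi$. We write $G\langle m\rangle$ for the twist of $G$ by a character $m\in\mathbb Z^N$. An integral piecewise linear function $U$ defines an equivariant line bundle $\mathcal O(U)$, whose weight at the fixed point of a maximal cell is $\nabla U$. An inequality $U\le U'$ gives a map $\mathcal O(U)\to\mathcal O(U')$. Put $L=\mathcal O(q)$ and $L_v=L\langle-bv\rangle$.

To obtain estimates independent of the levels, take the uncapped special fibre and glue to it a copy of both caps at every admissible level. Each cap is glued along the strata it shares with the adjacent layer. Dividing by $\Gamma_0$ gives one projective scheme $Y^*$. Every capped special fibre, modulo a lattice in $40N\mathbb Z^n$, is a union of components of a finite abelian étale cover of $Y^*$.

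The bundle $L$ is defined on $Y^*$. So are the line bundles and sections given by $\Gamma_0$-periodic functions on the vertices. Replace $q$ by a multiple, so that $L$ embeds $Y^*$ in a projective space $\mathbb P$. We also arrange that the embedding of the uncapped part lifts to Mumford's degenerating abelian variety over $\mathbb C[[\varpi]]$ [21].

For a union $P$ of components of such a cover, let $\Phi:D^b_{\mathbb G}(P)\to D^b(\mathbb P)$ forget the action and push forward.

**Proposition 2.1** *For $a$ large, independently of $P$, the categories $\Phi^{-1}\mathcal P(\phi)$ form a stability condition on $D^b_{\mathbb G}(P)$. Tensoring by $\mathcal O(U)$, with $U$ periodic and $|U|\le1$, changes phases by at most $\pi/4$.*

*Proof.* Extend each t-structure to $D_{qc}(\mathbb P)$, with aisle generated by $\mathcal P(>\psi)$.

Consider the structure sheaves and ideal sheaves of unions of components, the flat line bundles, and the stated $\mathcal O(U)$. Each has a filtration whose quotients come from a fixed finite list of sheaves on components. Hence their Castelnuovo–Mumford regularity is uniformly bounded, and so is that of their syzygies of any fixed order $J$. They therefore have resolutions whose first $J$ terms are sums of $L^{-s}$ with $0\le s\le s(J)$.

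Choose $J$ so large that the remaining term cannot lower phases, for degree reasons, and then choose $a$ large. Tensoring by any of these sheaves now lowers the phases of $\Phi G$ by at most $\pi/4$. Once the stability condition exists, applying this to inverse line bundles gives the bound in the other direction.

We use the inducing principle of [23]. Let $p$ be a finite morphism such that $p_*p^*$ preserves an aisle. The pulled back objects generate a t-structure for which $p_*$ is exact: it is right exact by hypothesis and left exact by adjunction. Since $p_*$ detects vanishing and bounded coherence, Harder–Narasimhan filtrations lift.

This applies first to $Y^*\subset\mathbb P$. The resulting stability condition is invariant under flat line bundles, since these preserve $Z$ and move phases little [7, Lemma 6.4]. So the principle applies to the covers of $Y^*$. Finally it applies to the inclusion of $P$, for which $p_*p^*G=\mathrm{cone}(G\otimes I_P\to G)$.

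It remains to add equivariance. The charge takes values in a lattice, so the heart is noetherian for a dense set of $\psi$ [1]. For affine $S$, give $D_{qc}(P\times S)$ the t-structure detected by pushforward to $P$. On $\mathbb P\times S$ this is the constant t-structure of [1], [23]. Let $\alpha$ be the autoequivalence of $D_{qc}(P\times\mathbb G)$ given by the action.

If $G$ is in the coherent heart, the open heart property [1, Proposition 3.3.2] puts $\alpha^{\pm1}(G\boxtimes\mathcal O)$ in the heart near $1\in\mathbb G$. So the generic point $\eta$ of $\mathbb G$ acts exactly over $\mathbb C(\mathbb G)$. For a closed point $g$, so does $\eta g$, which differs from $\eta$ by a field automorphism. Hence $g$ acts exactly. All fibres of $\alpha^{\pm1}(G\boxtimes\mathcal O)$ are thus in the heart, and $\alpha$ is exact by [1, Corollary 3.3.3].

The t-structure therefore descends to $D_{qc}([P/\mathbb G])=\lim D_{qc}(P\times\mathbb G^k)$. Cutting at such $\psi$ between the phases of $\Phi G$ lifts its Harder–Narasimhan filtration. $\square$

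Fix $a$ large enough for this proposition and for the generic fibre of Mumford's family. Put $c=ab$, and rescale so that
$$Z(G)=(i/c)^N\chi(G\otimes L^{-ia}).$$
The remaining even shift of phases is fixed in Proposition 4.2. Sheaves have phases in $[-C_0,C_0]$, with $C_0=C_0(N)$.

### Scaling

Fix a width $j>0$ and a sequence $h\to0$. Choose lattices $\Gamma\subset\mathbb Z^n$ with $h\Gamma\to\Lambda$ that are eventually contained in $R\mathbb Z^n$ for each fixed $R$. We identify $\mathbb C^n/h\Gamma$ with $X$ by linear maps tending to the identity.

Let $\mathcal W$ be the degeneration capped at levels asymptotic to $\pm j/h$. Let $W$ be its special fibre modulo $\Gamma$, and let $\mathcal D=D^b_{\mathbb G}(W)$. To a vertex $v$ and a weight $m$ we attach the point $z(v,m)=hv+ihm/c$ of $X\times\mathbb C$. For $G\in\mathcal D$ put
$$H_{v,m}(G)=\bigoplus_{s=0}^{\dim\mathbb P}H^*\big(G\otimes[\mathcal O(-D_v)\to\mathcal O]\otimes L_v^s\big)_m,\qquad \|G\|=\sum_{v,m}\dim H_{v,m}(G)\,\delta_{z(v,m)}.$$

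The total measure of $\|G\|$ is comparable to $M(G)$, uniformly in $h$. Indeed, sum the two-term complexes over each class of $v$ modulo $\Gamma_0$. This gives finitely many perfect complexes on $Y^*$, and $\mathrm{cone}(\varpi)=\mathcal O\oplus\mathcal O[1]$ is an iterated extension of twists of them. The $L^s$ generate the perfect complexes, so the claim follows from (2.2).

For a $C^2$ function $u$, put $U(v)=\lfloor c\,u(hv)/h^2\rfloor$, extended over the prisms with the rounded slope. Then $\mathcal O(U)|_W$ is filtered by line bundles on the $D_v$, which we call *tiles*. Up to translations and characters they belong to a finite list, which depends only on a bound for $D^2u$. The measure of each tile lies within $O(h)$ of a point on the graph of $du$.

## 3 Locality of stability

A *box* is the union of the $D_v$ with $v$ in a cube of side $R$. For each $R$ there are finitely many boxes up to translation. An object has *bounded amplitude* if its cohomology lies in a range of degrees independent of $h$.

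**Lemma 3.1** *An object $G\in\mathcal D$ of bounded amplitude has a filtration of bounded length whose quotients are direct sums of objects supported on sets of bounded lattice diameter. Their total mass is at most $CM(G)$.*

*Proof.* An object supported set-theoretically on some components is pushed forward from the union of these components and their neighbours. By Proposition 2.1, truncation therefore spreads supports by at most one lattice step.

Split $G$ into boundedly many pieces, each with phases in an interval of length $\pi/4$, and consider one piece. Let $D$ be the sum of the $D_v$ with $v_1\in[0,20N)$ modulo $40N$, and let $D'$ be the sum of the others. Their equations $s,s'$ satisfy $ss'=\varpi$. We obtain a complex
$$G\xrightarrow{s'}G(-D)\xrightarrow{s}G\xrightarrow{s'}G(-D)$$
whose terms lie in one heart.

The cokernel of $s$ is a truncation of $\mathrm{cone}(s)$. It is therefore supported near $D\cap\operatorname{supp}G$, and its mass is at most $CM(G)$ by (2.2). The image of $s$ is the image of $\operatorname{coker}s'\to\ker s'$, so it is supported near $D'\cap\operatorname{supp}G$. Its mass is bounded by subadditivity.

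Repeat the procedure on both pieces with $v_2,\dots,v_N$. Supports spread by fewer than $5N$ steps in total. Each final piece is thus supported on a disjoint union of bounded sets. $\square$

**Lemma 3.2** *Suppose $G$ has a filtration of length $l$ whose quotients are sums of pieces located at points of a Euclidean space or a flat cylinder. Suppose pieces at distance greater than $\rho$ have no morphisms in any degree. Given a cubical grid, there is a morphism $\bigoplus G_\nu\to G$, with $G_\nu$ built from pieces in the $\nu$th cube, whose cone is built from pieces within $l\rho$ of the walls.*

*Proof.* At level $k$, keep the pieces farther than $k\rho$ from the walls. They are orthogonal to all pieces discarded at lower levels. So their attaching maps lift to the object already built. Kept pieces in different cubes are orthogonal. $\square$

Let $\alpha_s$, $s\ge0$, be finitely many numbers with $\sum\alpha_ss^l=(i/c)^N(-ia)^l$ for $0\le l\le N$. For $G$ on a box with base vertex $v$, and a function $\varphi$ on $X\times\mathbb C$, put
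$$Z[\varphi](G)=\sum_{s,m}\alpha_s\,\varphi(z(v,m))\,\chi(G\otimes L_v^s)_m.\tag{3.1}$$
Thus $Z[1]=Z$.

**Lemma 3.3** *Let $g$ be a polynomial in $e^{\lambda z_N}$, with $\lambda$ real. For small $h$ there is a homomorphism $Z_g:K_0(\mathcal D)\to\mathbb C$, linear in $g$, with $Z_1=Z$ and $|Z_g|\le CM$. On boxes of side $R$ it satisfies $|Z_g-Z[g]|\le C_RhM$, for suitable $\alpha_s$.*

*Proof.* Take $g=e^{\lambda z_N}$, and let $G$ lie on a box. By the localization formula, for generic $\xi$,
$$\chi(s,\xi):=\sum_m\chi(G\otimes L_v^s)_m\,e^{i\xi\cdot m}=\sum_\tau a_\tau(\xi)\,w_\tau^s,\qquad w_\tau=e^{i\xi\cdot(\nabla q|_\tau-bv)}.$$
Here $\tau$ runs over the maximal cells meeting the box. The right side defines $\chi(-ia,\xi)$ for small $\xi$.

Let $\sum\beta_s(\xi)w^s$ be the polynomial that interpolates $w^{-ia}$ at the points $w_\tau$. Its coefficients are holomorphic near $\xi=0$, and $\chi(-ia,\xi)=\sum\beta_s(\xi)\chi(s,\xi)$. Define
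$$Z_g(G)=(i/c)^Ne^{\lambda hv_N}\chi(-ia,\xi),\qquad \xi=(0,\dots,0,\lambda h/c).$$
The estimate on boxes holds with $\alpha_s=(i/c)^N\beta_s(0)$.

The localization formula shows that this value is independent of the box and of $v$, and that it is $\Gamma$-invariant. The group $K_0(\mathcal D)$ is generated by classes on components, with relations coming from their pairwise intersections. So $Z_g$ is well defined. The bound $|Z_g|\le CM$ follows by applying Lemma 3.1 to semistable objects. $\square$

Given positive numbers $\mathfrak m=\mathfrak m_h$, call a quantity *negligible* if it is $o(\mathfrak m)$, and call an object negligible if its mass is. A sequence $G=G_h$ is *tame* if it has bounded amplitude and mass $O(\mathfrak m)$. Write $E\approx E'$ if the two objects are joined by boundedly many morphisms with negligible cones.

**Proposition 3.1** *Let $G$ be tame. There are points $z_\nu$, radii $r_h\to0$, and a morphism $\bigoplus G_\nu\to G$ with negligible cone, such that*
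$$\sum_\nu\|G_\nu\|\big(B(z_\nu,r_h)^c\big)\qquad\text{and}\qquad\sum_\nu|Z_g(G_\nu)-g(z_\nu)Z(G_\nu)|\tag{3.2}$$
*are negligible, for $g$ in any given finite-dimensional space as in Lemma 3.3. If $G$ is a sum of objects on boxes of fixed side, these may be split separately. The second estimate then also holds for $Z[\varphi]$, with $\varphi$ bounded and Lipschitz.*

*Proof.* By a diagonal argument it suffices to make all errors at most $\delta\mathfrak m$, for fixed $\delta>0$ and small $h$. Apply Lemmas 3.1 and 3.2 with a grid of large side $R$. By averaging, the grid can be placed so that the discarded mass is at most $C\mathfrak m/R$. This reduces us to an object $G$ on a box $P$. From now on constants may depend on $R$.

Resolve the diagonal of $P$ equivariantly by sums of twists of $L^{-s}\boxtimes L^{-s}$, and stop after $J$ terms. This gives a morphism $G'\to G$ whose fibre is bounded and lies in degrees at most $C-J$. The object $G'$ has a filtration of length $J$ by sums of pieces
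$$L_v^{-s}\langle m\rangle\otimes H^*(G\otimes L_v^{-s})_{m'},\qquad |m-m'|\le C,$$
suitably shifted. Their total mass is at most $CM(G)$, and pieces with distant weights are orthogonal.

Apply Lemma 3.2 to a grid of side $R'$ in the weight lattice. We obtain $\bigoplus G'_\nu\to G'$, with cone of mass at most $CM(G)/R'$. Fix $\psi$ above the phases of $G$. Take $J$ so large that the fibre of $G'\to G$ has phases above $\psi+\pi$. Let $G_\nu$ be the part of $G_\nu'$ with phases at most $\psi$.

The fibre of $\bigoplus G_\nu\to G$ is the corresponding truncation of the fibre of $\bigoplus G'_\nu\to G$. By subadditivity of $d_{\psi'}$ for $\psi'\le\psi$, its mass is at most $CM(G)/R'$.

To locate the $G_\nu$, let $H_m$ be one of the functors $H_{v,m}$, or one of the functors $H^*(\,\cdot\otimes L_v^s)_m$ used in (3.1). Suppose $m$ lies well inside the $\nu$th cube. Then $H_m(G'_\nu)=H_m(G')$, and this surjects onto $H_m(G)$ for degree reasons. Hence $\dim H_m(G_\nu)\ge\dim H_m(G)$. On the other hand,
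$$\sum_{\nu,m}\dim H_m(G_\nu)\le\sum_m\dim H_m(G)+CM(G)/R'.$$
Place the grid so that the weights near its walls contribute at most $CM(G)/R'$ to the sum on the right. Then the pairs $(\nu,m)$ with $m$ outside the $\nu$th cube contribute at most $CM(G)/R'$ on the left.

Take $z_\nu=z(v,m_\nu)$ with $m_\nu$ in the $\nu$th cube, and take $R'$ large. Both estimates follow, using (3.1) and Lemma 3.3. $\square$

For $V\subset X\times\mathbb C$, write $G_V=\bigoplus_{z_\nu\in V}G_\nu$. Call $V$ *good* if $\|G\|$ is negligible on the $r_h$-neighbourhood of $\partial V$. After passing to a subsequence, all but countably many balls with a given centre are good. So are slabs in $x_N$ whose endpoints avoid a countable set.

**Lemma 3.4** *Let $G\to G'$ be a morphism of tame objects, and let $V$ be good for both. If the measure of the cone is negligible on $V$, then $G_V\approx G'_V$.*

*Proof.* Consider $G_V\to G\to G'\to\mathrm{cone}(G'_{V^c}\to G')$. On $V$, each of the three cones has negligible measure. Off $V$, the two ends have negligible measure. So the composite has negligible cone. Its target is $\approx G'_V$. $\square$

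We now deform the volume form. Fix a positive integer $p$ and a number $\rho>2j$, and put
$$f_r=\Big(\frac{1+re^{-z_N/\rho}}{1+r}\Big)^p\quad(0\le r\le\tfrac12),\qquad f=f_{1/2}.\tag{3.3}$$
The functions $\log f_r$ and $\partial_r\log f_r$ are bounded on the slab.

**Proposition 3.2** *For small $h$, the stability condition on $\mathcal D$ deforms along a path with central charges $Z_{f_r}$. Phases and logarithms of masses move with speed bounded independently of $h$.*

*Proof.* Put $\Theta=1+\sup|\partial_r\log f_r|$. Suppose the path has reached $r$ with speed at most $\Theta$. Its mass $M^r$ is then comparable to $M$, and its semistable objects have bounded amplitude after a shift.

Apply Proposition 3.1 to any sequence $G$ of such objects, with $\mathfrak m=M(G)$. Up to negligible errors,
$$|\partial_rZ_{f_r}(G)|=\Big|\sum\partial_r\log f_r(z_\nu)\,Z_{f_r}(G_\nu)\Big|\le(\Theta-1)\sum M^r(G_\nu)=(\Theta-1)|Z_{f_r}(G)|.$$
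So for small $h$, uniformly in $r$, every semistable object satisfies
$$|Z_{f_{r'}}-Z_{f_r}|\le\big((\Theta-\tfrac12)|r'-r|+C|r'-r|^2\big)|Z_{f_r}|.$$

The masses of nonzero objects are bounded below by (2.2), which gives uniform local finiteness. Bridgeland's theorem [7, Theorem 7.1], which does not require $K_0$ to have finite rank, continues the path by a definite step. The speed on this step is again at most $\Theta$. $\square$

Write $M^f$ and $d^f_\psi$ for the invariants at the end of the path.

**Lemma 3.5** *Let $E$ be a fixed object on a box. Let $E_z$ be obtained from it by a translation and a character, so that its measure lies within $O(h)$ of $z$. Then, uniformly in $z$ and $\psi$,*
$$d^f_{\psi+\arg f(z)}(E_z)=|f(z)|\,d_\psi(E)+o(1).$$

*Proof.* Let $A\to E_z\to B$ be a truncation at any phase and any $r$. Split $A$ and $B$ with $\mathfrak m=1$. Negligible objects are then zero for small $h$.

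Let $V$ be the complement of a good ball about $z$ whose radius tends to zero. By Lemma 3.4, the direct summand $A_V$ of $A$ is isomorphic to a summand of $B[-1]$. Their phases are disjoint, so $A_V=0$. By (3.2), $Z_g(A)=g(z)Z(A)+o(1)$. The same therefore holds for every cohomology object $E^0$ of $E_z$.

The function
$$|f_r(z)|^{-1}d^{f_r}_{\psi+\arg f_r(z)}(E_z)=\mathrm{Im}\big(e^{-i\psi}Z_{f_r}(E^0)/f_r(z)\big)$$
is Lipschitz in $(r,\psi)$. At almost every point $E^0$ is locally constant, so the $r$-derivative is $o(1)$. Integrate in $r$. $\square$

## 4 Lagrangian cycles

In this section and the next, $\mathfrak m=h^{-N}$. Complexes on $\mathcal W$ are bounded, coherent, and equivariant for $\mathbb G$ and $\Gamma$. They are perfect because $\mathcal W$ is smooth. We write $F|_W$ for derived restriction, and $F/\varpi^k$ for the cone of $\varpi^k$.

Let $\mathcal T$ be the category of complexes supported on the special fibre, and let $\iota$ be the inclusion of that fibre. For $G\in\mathcal D$ there is a triangle
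$$G[1]\to(\iota_*G)|_W\to G.\tag{4.1}$$
By adjunction, $\iota_*$ is fully faithful on each heart $\mathcal P(\psi,\psi+\pi]$ and creates no negative extensions. By [5, 1.3.13–1.3.14], the extension closure of its image is the heart of a bounded t-structure on $\mathcal T$.

Thus $d_\psi$ and $d^f_\psi$ extend to subadditive functions on $\mathcal T$ that satisfy the second identity in (2.1). For each $\psi$, every object has a filtration by objects of $\mathcal D$ along which $d_\psi$ is additive. For the undeformed condition, the same holds on the uncapped degeneration and its compact quotients, and $d_\psi$ can be computed after pushing forward to $\mathbb P$.

Perfect complexes can be cut directly. Partition the components into divisors $P$. The cone of
$$F/\varpi^k\longrightarrow\bigoplus_PF\otimes\mathcal O_{kP}\tag{4.2}$$
is filtered by restrictions of $F$ to intersections $D_v\cap D_w$ across the walls, twisted by line bundles from a finite list depending on $k$. These have total mass at most $C_k$ times the measure of $F|_W$ near the walls. Up to terms of the same kind, $F\otimes\mathcal O_{kP}$ is filtered by $k$ copies of $F|_P$.

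We now attach a cycle to $F$, over the interior of the slab:
$$\mathcal C(F)=\sum_\tau\tau\times\mathcal C_\tau .$$
For a maximal simplex $\tau$, the $0$-chain $\mathcal C_\tau$ is the virtual set of weights of $F$ at its fixed point. For $\tau$ of codimension $l\ge1$, it is the unique compact $l$-chain in finitely many translates of $\tau^\perp$ that cancels the boundary over $\tau$.

This chain exists. For $l=1$, the two adjacent sets of weights agree on the stabilizer of the corresponding curve. For $l\ge2$, the prescribed boundary is an $(l-1)$-cycle in each translate.

Transported by $(v,m)\mapsto z(v,m)$, the chain $\mathcal C(F)$ is an integral Lagrangian cycle, additive in $F$. For $F=\mathcal O(U)$ it is the completed graph of $\nabla U$.

Say that $G\in\mathcal D$ *has phase zero* if $\int_{\psi\notin(-\pi,0)}d^f_\psi(G)\,d\psi$ is negligible. In that case $M^f(G)-\mathrm{Re}\,Z_f(G)$ is negligible.

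**Proposition 4.1** *Suppose $G=F|_W$ is tame. Along a subsequence, $\mathcal C(F)$ converges to an integral Lagrangian cycle $\mathcal C$ in $\{|x_N|<j\}$, and*
$$\int|f|\,d\|\mathcal C\|\le\limsup h^NM^f(G).$$
*If $V$ is a good open set and $G_V$ has phase zero, then $f\hat\Omega$ is positive on $\mathcal C$ in $V$, and*
$$\int_V|f|\,d\|\mathcal C\|\le\limsup h^N\mathrm{Re}\,Z_f(G_V).$$

*Proof.* The equivariant $K$-group of $D_v$ is free over the character ring, and its Euler pairing is perfect. Fix bases $e_l$, compatibly with translations, and write $[F|_{D_v}]=\sum a_{v,l,m}\,e_l\langle m\rangle$. Pairing with the dual basis gives $\sum|a_{v,l,m}|\le CM(G)$. For $v\in\tau$, the chain $\mathcal C_\tau$ depends linearly on this class and commutes with character twists. Hence $\mathcal C(F)$ has mass at most $Ch^NM(G)$, and the Federer–Fleming theorem gives the limit.

Let $\varphi$ be smooth with compact support in the slab. Divide $W$ into boxes $P$ of side $R$, so that $\|G\|$ has measure $O(\mathfrak m/R)$ near the walls. Use $s=0,\dots,N$ in (3.1). We claim that
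$$h^N\sum_PZ[\varphi](F|_P)=\mathcal C(\varphi\hat\Omega)+O(1/R)+o(1).\tag{4.3}$$

On a box, freeze $x$ in $\varphi$ and form the nonequivariant classes $F_v^\varphi=\sum a_{v,l,m}\varphi(m)e_l$. Up to a total error $O_R(h\mathfrak m)$, they agree on intersections. So their Chern characters define a functional on the Chow group of $P$, up to the same error. By Riemann–Roch [11], $\sum_m\varphi(m)\chi(F|_P)_m$ is the value of this functional on $(1-e^{-P})\,\mathrm{td}(\mathcal W)$.

The Todd class is a periodic polynomial in the $D_w$, and $P\cdot D_w=0$ unless $w$ is near a wall. Hence this class is $\sum_{D_v\subset P}[D_v]$, plus strata near the walls with bounded coefficients. Moreover,
$$\int_{D_v}\mathrm{ch}\,F_v^\varphi=\int_{\mathcal C_v}\varphi\,dm$$
up to the same error. Indeed, ample line bundles generate the $K$-group, and for them $\mathcal C_v$ is the moment polytope. Therefore
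$$h^N\sum_{P,m}\varphi\,\chi(F|_P)_m=c^N\,\mathcal C(\varphi\,dy_1\wedge\dots\wedge dy_N)+O(1/R)+o(1).$$

Apply this on the universal cover to $F\otimes L^s$. Its cycle converges to the image of $\mathcal C$ under the shear $y\mapsto y+sx/a$. To see this, repeat the construction of $\mathcal C(F)$ with the weights at $\tau$ moved by $rs\nabla q|_\tau$, and then apply $m\mapsto m-rsbv$. As $r$ runs from $0$ to $1$, the cycles sweep out a chain of mass $O(h^{N+1}\sum|a_{v,l,m}|)=O(h)$.

So the term with index $s$ gives $c^N\mathcal C\big(\varphi\bigwedge_l(dy_l+\frac sa dx_l)\big)$. Summing with the coefficients $\alpha_s$ proves (4.3).

Now let $R\to\infty$ slowly. By (4.2) and Lemma 3.4, we may replace $G$ by $\bigoplus F|_P$. Proposition 3.1 then gives
$$h^N\sum_\nu\varphi(z_\nu)Z_f(G_\nu)\longrightarrow\mathcal C(\varphi f\hat\Omega).$$
Since $|\hat\Omega|=1$ on Lagrangian planes, the first inequality follows. If $G_V$ has phase zero, then $\sum_{z_\nu\in V}\big(|Z_f(G_\nu)|-\mathrm{Re}\,Z_f(G_\nu)\big)$ is negligible. This gives the remaining assertions. $\square$

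We also need the converse statement, that a smooth Lagrangian has its expected phase. Rounding errors may spoil this modulo $\varpi$, but they disappear modulo high powers of $\varpi$. For a symmetric matrix $\mathsf A$, let $\theta(\mathsf A)=\operatorname{tr}\arctan\mathsf A$.

**Proposition 4.2** *Let $\mathsf A$ be rational, and let $F=\mathcal O(\lfloor\frac c2\mathsf Av\cdot v\rfloor)$. Let $E=F\otimes\mathcal O_{kP}$ for an interior box $P$ of side $R$. Let $h\to0$, then $R\to\infty$ through sufficiently divisible integers, and then $k\to\infty$. Uniformly in $z$ and $\psi$,*
$$\frac{d^f_\psi(E_z)}{kR^N}-|f(z)\det(1+i\mathsf A)|\operatorname{sn}\big(\theta(\mathsf A)+\arg f(z)-\psi\big)\longrightarrow0.$$

*Proof.* Suppose first that $f=1$. The bundle $F$ descends to Mumford's family for some lattice $\Gamma'\subset\Gamma_0$. As in Proposition 2.1, the stability condition on $\mathbb P$ induces one on the geometric generic fibre. That fibre is an abelian variety, on which line bundles are stable for every numerical stability condition [10]. By Riemann–Roch, $Z(F)=\operatorname{covol}(\Gamma')\det(1+i\mathsf A)$. So the phase $\phi(\mathsf A)$ of $F$ is congruent to $\theta(\mathsf A)$ modulo $2\pi$.

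Suppose $\mathsf A'-\mathsf A$ is rational, nonnegative and of rank one. On a common cover, $F'\otimes F^{-1}$ is pulled back from an ample bundle on an elliptic curve. Then $\mathrm{Hom}(F,F')$ and $\mathrm{Ext}^1(F',F)$ are nonzero, so $\phi(\mathsf A')-\phi(\mathsf A)\in[0,\pi]$. The same holds for $\theta$ by interlacing. Such steps connect all rational matrices, so $\phi-\theta$ is constant. We fix the even shift in §2 so that it is zero.

Let $\mathcal F$ be the pushforward of $F$ to $\mathbb P$ over $\mathbb C[[\varpi]]$. By Theorem 2.1, after adjoining a root of $\varpi$ there is a model of its generic fibre with semistable special fibre. This model maps to the base change of $\mathcal F$ with torsion cone. That cone, taken modulo $\varpi^k$, has mass bounded independently of $k$. Hence
$$d_\psi(\mathcal F/\varpi^k)=k\,|Z(F)|\operatorname{sn}(\theta(\mathsf A)-\psi)+O(1).$$

Passing from $\Gamma'$ to $R\mathbb Z^N$ multiplies the left side by the index, by invariance under flat line bundles. Cutting along the faces of a fundamental cube, as in (4.2), changes it by $O_k(R^{N-1})$. This proves the case $f=1$.

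For general $f$, it suffices to treat sequences along which $\psi-\arg f(z)$ tends to some $\psi_0$. Choose a filtration of $E$ along which $d_{\psi_0}$ is additive, and apply Lemma 3.5 to its quotients. This gives the asserted value as an upper bound, for $\psi$ and likewise for every $\psi+l\pi$. At most one of these bounds is nonzero. Since $Z_f(E_z)=f(z)Z(E)+o(1)$, the second identity in (2.1) forces equality. $\square$

## 5 Proof of Theorem B

**The obstacles.** Take $K=C_0+(N+4)\pi$. Put $u^-=u_0-K\varepsilon x_N$ and $u^+=u^-+\beta(x_N)$. Here $\beta$ is smooth, positive on an interval $(0,C\varepsilon^{-2})$, and zero elsewhere. We choose it so that $\Psi=\varepsilon^{-1}\partial_Nu^+$ has these properties:

- On $[0,\kappa\varepsilon]$ it increases from $-K$ to $K$, and it is linear where $|\Psi|\le K-1$.
- On $[\kappa\varepsilon,\varepsilon^{-2}]$ it equals $K$.
- Everywhere $|\Psi|\le K+1$ and $|\beta''|\le C/\kappa$.

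Let $\Sigma^\pm$ be the graphs of $du^\pm$. Let $\mathcal K$ be the part of $\Sigma^+\cup\Sigma^-$ over $\operatorname{supp}\beta$.

Fix a large width $j$. In (3.3) take $\rho=p\varepsilon/3$, with $p$ so large that $|\log f+z_N/\varepsilon|\le1/j$ for $|z_N|\le2j$. Thus $\arg f$ is close to $K$ on $\Sigma^-$. It is close to $-K$ on $\Sigma^+$ over $[\kappa\varepsilon,\varepsilon^{-2}]$.

Perturb $u^+$ inside $\{\beta>0\}$, by at most $1/j$ in $C^2$ and keeping $u^+\ge u^-$. Do this so that it is a quadratic polynomial with rational Hessian on finitely many cubes, which cover $\{\beta>0\}$ up to measure $1/j$. Cutting off Taylor polynomials on small cubes achieves this.

Let $F^\pm=\mathcal O(U^\pm)$ be the discretizations from §2. After a further perturbation that vanishes as $h\to0$, on slightly smaller cubes $U^+$ is a rounded rational quadratic form plus an integral affine function.

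**The truncation.** All phases now refer to $Z_f$. The sheaf $Q=F^+/F^-$ lies in $\mathcal T$. Let $A\to Q\to B$ be its truncation at $\psi=0$, and let $F$ be the fibre of $F^+\to B$. We obtain triangles
$$F^-\to F\to A,\qquad B[-1]\to F\to F^+.\tag{5.1}$$

Put $A_0=A|_W$ and $B_0=B[-1]|_W$. By (4.1), $A_0$ has positive phases, $B_0$ has nonpositive phases, and $Z_f(A_0)=0$. Both have bounded amplitude. They fit in a triangle $B_0\to A_0\to Q|_W$.

It follows that $d^f_\psi(A_0)$ vanishes for $\psi\le-\pi$, and is at most $d^f_\psi(Q|_W)$ for $\psi\ge0$. For $-\pi<\psi<0$, it is at most $\sum_{l\ge1}d^f_{\psi+l\pi}(A_0)$ by (2.1). Integrating, and applying Lemma 3.5 to the tiles of $F^\pm$, we get
$$M^f(A_0)\le2M^f(Q|_W)\le C(u_0,\kappa)\,\varepsilon\,h^{-N}.\tag{5.2}$$
The constant is independent of $j$ and $\varepsilon$. So $A_0$, $B_0$ and $F|_W$ are tame. Along a subsequence, $\mathcal C(A)$ converges to a cycle $\mathcal C_j$, and $\mathcal C(F)$ converges to $S_j=\mathcal C_j+\Sigma^-$.

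**The equation.** Let $V$ be a good ball at distance greater than $2/j$ from $\mathcal K$. By Lemma 3.4, $(A_0)_V\approx(B_0)_V$. The left side has negligible $d^f_\psi$ for $\psi\le-\pi$, and the right side for $\psi\ge0$. So $(A_0)_V$ has phase zero, and $f\hat\Omega$ is positive on $\mathcal C_j$ in $V$.

Next let $V$ be a good slab whose closure lies in $\{\kappa\varepsilon<x_N<\varepsilon^{-2}\}$, and let $P$ be the corresponding divisor. By (4.2), $A|_P$ and $B[-1]|_P$ are direct summands of $A_0$ and $B_0$ up to negligible cones. Applying Lemma 3.5 to tiles shows that $d^f_\psi(F^-|_P)$ is negligible for $\psi\le-\pi$, and $d^f_\psi(F^+|_P)$ is negligible for $\psi\ge0$.

By (5.1), $F|_P$ has phase zero. Since $F|_P\approx(F|_W)_V$, the form $f\hat\Omega$ is positive on $S_j$ in $V$.

**The sharp area bound.** Write $\delta_l=d^f_{-\pi/2+l\pi}$, so that $\mathrm{Re}\,Z_f=\sum(-1)^l\delta_l$. Fix $k$. Since $F|_P$ has phase zero, (4.2) gives
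$$k\,\mathrm{Re}\,Z_f(F|_P)\le\delta_0(F/\varpi^k)+o(\mathfrak m).$$

Take (5.1) modulo $\varpi^k$. The first triangle shows that $\delta_l(F/\varpi^k)$ is negligible for $l\le-1$. The second shows that $F/\varpi^k\to F^+/\varpi^k$ is injective on the cohomology object with index $l=1$, and is an isomorphism for $l\ge2$. These two complexes have the same charge. Therefore
$$\delta_0(F/\varpi^k)\le\sum_{l\le0}(-1)^l\delta_l(F^+/\varpi^k)+o(\mathfrak m).$$

Cut $F^+/\varpi^k$ into boxes. Those outside $\operatorname{supp}\beta$ contribute negligibly, since $\arg f$ is close to $K$ there. Proposition 4.2 computes the contribution of those inside the quadratic cubes. The others contribute $O(k\mathfrak m/j)$ once $R$ is large.

Let $h\to0$, $R\to\infty$, $k\to\infty$, and finally $j\to\infty$. By (5.2), a subsequence of $\mathcal C_j$ converges to a cycle $\mathcal C$ in $X\times\mathbb C$ with
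$$\int e^{-x_N/\varepsilon}\,d\|\mathcal C\|\le C(u_0,\kappa)\,\varepsilon.\tag{5.3}$$
The form $e^{-z_N/\varepsilon}\hat\Omega$ is positive on $\mathcal C$ outside $\mathcal K$. The cycle $S=\mathcal C+\Sigma^-$ satisfies assertion 2. By Proposition 4.1, the integral in assertion 3 is at most
$$\mathrm{Re}\int_{\Sigma^+\cap\{\vartheta\le\pi/2\}}e^{-z_N/\varepsilon}\hat\Omega,\qquad \vartheta=\theta(D^2u_0)+\arctan\beta''-\Psi.$$

The part beyond $x_N=\varepsilon^{-2}$ is exponentially small. For each point of $\Sigma$, the remaining part of $\{\vartheta\le\pi/2\}$ is a single arc, by the choice of $\Psi$. The arc begins where $x_N\ge0$. So the integral of $e^{-z_N/\varepsilon}dz_N$ over it has modulus at most $\varepsilon(1+e^{-\varepsilon^{-3}})$. Together with (5.3), this proves assertion 3.

**The boundary condition.** Where $e^{-z_N/\varepsilon}\hat\Omega$ is positive on a cycle, the cycle is calibrated for the weight $e^{-x_N/\varepsilon}$. It is therefore stationary for that weight, and $H=-e^\perp/\varepsilon$, where $e=\partial/\partial x_N$.

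Test stationarity with the fields $\chi(x_N)e^{x_N/\varepsilon}e$. The pushforwards to the $x_N$-axis of the mass weighted by $|e^T|^2$ and by $|e^\perp|^2$ are then
$$\mathfrak a\,dx_N\qquad\text{and}\qquad-\varepsilon\,d\mathfrak a,\tag{5.4}$$
for a nonincreasing function $\mathfrak a\ge0$. On $\{x_N<0\}$, the bound (5.3) forces $\mathfrak a=0$ for $\mathcal C$. So $\mathcal C$ vanishes there.

Now test with $\gamma(y_N)\,\partial/\partial y_N$, where $\gamma$ is bounded, nondecreasing, and zero near $\{|y_N|\le(K+1)\varepsilon\}$. Finiteness of the weighted mass justifies this. We find that the tangential gradient of $y_N$ vanishes on the part of $\mathcal C$ with $|y_N|>(K+1)\varepsilon$. That part is therefore stationary by itself. It vanishes for $x_N<0$, so by (5.4) it vanishes everywhere. This proves assertion 1. $\square$

## 6 Proof of Theorem A

After a rigid motion, $\Sigma_\infty=\mathbb R^n/\Lambda$. The Hamiltonian isotopy lifts to the cover $X=T^*T^n$. We construct the flow in $X$ and then project it to $T^{2n}$.

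We use the following splitting twice. Suppose an integral Brakke flow in $X\times\mathbb C^l$ has Lagrangian tangent planes and is supported in $X\times\Pi$, for a Lagrangian plane $\Pi$. Then every tangent plane contains $\Pi$. For $e\in\Pi$, Brakke's perpendicularity theorem [6] gives
$$\int\partial_e\varphi\,d\mu_t=-\int\varphi\,H\cdot e\,d\mu_t=0.$$
After passing to left limits at exceptional times, the flow is therefore the product of $\Pi$ with an integral Brakke flow in $X$ [12, §8].

**Graphs.** Suppose first that $\Sigma$ is a graph. Take $\kappa,\varepsilon\to0$ in Theorem B, with $C(u_0,\kappa)\varepsilon\to0$.

By (5.4), the integral in assertion 3 is at least $\varepsilon\,\mathfrak a(\kappa\varepsilon+)(e^{-\kappa}-e^{-\varepsilon^{-3}})$. So $S$ has mass at most $\mathrm{Area}(\Sigma)+o(1)$ over each unit interval of the calibrated region. The translates $S_t=S-(t/\varepsilon)e$ form a Brakke flow there. By [12], a subsequence converges for $t>0$ to an integral Brakke flow. At almost every time, the convergence holds as varifolds along a further subsequence. The limit is thus Lagrangian and lies in $\{y_N=0\}$. It splits as $\mu_t\times\mathbb R$, with $\mu_t(X)\le\mathrm{Area}(\Sigma)$.

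Put $t=\varepsilon x_N$ and $\theta=y_N/\varepsilon$. In the calibrated region, $\theta$ is a Lagrangian angle of $S$. For an $n$-form $\alpha$ on $X$, the Lefschetz isomorphism gives $d\alpha=\omega\wedge\alpha'$. Since $S$ is a Lagrangian cycle,
$$S(d\chi(t)\wedge\alpha)=S(\chi\,dt\wedge d\theta\wedge\alpha')=\pm S(\chi\theta\,dt\wedge d\alpha').$$
Hence the slices of $S$, projected to $X$, subconverge to integral Lagrangian cycles $T_t$. They satisfy $T_0=\Sigma$, $\|T_t\|\le\mu_t$, and
$$|T_t(\alpha)-T_s(\alpha)|\le(K+1)\int_s^t\!\!\int|d\alpha'|\,d\mu_r\,dr.\tag{6.1}$$

It follows that $\mu_{0+}\ge\|\Sigma\|$, and the mass bound forces equality. While the smooth flow $\Sigma_t$ exists, $\mu_t$ is supported on it by [2]. Its multiplicity is constant in space, nonincreasing in time, and positive because $T_t\ne0$. So $\mu_t=\|\Sigma_t\|$.

**The angle.** Work on the universal cover, with $\varphi=e^{-\sqrt{1+|z|^2}}$, and let $\gamma\ge0$ be smooth and convex. Since $\theta$ is a linear function on the ambient space, integration by parts gives
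$$\frac d{dt}\int\gamma(\theta)\varphi\,d\|S_t\|\le\int\gamma(\theta)\big(\mathrm{div}_{S_t}\nabla\varphi+2\nabla\varphi\cdot H-\varphi|H|^2\big)\,d\|S_t\|\le C\int\gamma(\theta)\varphi\,d\|S_t\|.$$
For $t\ge t_0>0$, cutting off outside the calibrated region adds an error that tends to zero with $\varepsilon$.

Choose a small $t_0$ at which $\int|H|^2$ is locally bounded along a subsequence. Both the currents $S_{t_0}$ and their masses converge to those of $\Sigma_{t_0}\times\mathbb R$. Hence $e^{i(\theta-\theta_{t_0})}\to1$ in measure, where $\theta_{t_0}$ extends the angle of $\Sigma_{t_0}$.

We have $|\nabla\theta|=|H|$. By the coarea formula, for each integer $l$ the part of $S_{t_0}$ where $\theta-\theta_{t_0}$ is near $2\pi l$ can be cut out with boundary mass tending to zero. By the constancy theorem, exactly one $l$ carries the limit. It is bounded in terms of $K$. Letting $t_0\to0$ along a subsequence, we obtain for one $l$
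$$\limsup_{\varepsilon\to0}\int\gamma(\theta-2\pi l)\,\varphi\,d\|S_t\|\le e^{Ct}\int_{\Sigma\times\mathbb R}\gamma(\theta)\,\varphi.\tag{6.2}$$
Here $C$ depends only on the dimension.

**General initial data.** By [25], $\Sigma$ has a generating function $\mathcal S:T^n\times\mathbb R^k\to\mathbb R$ that equals a nondegenerate quadratic form $\mathsf Q(\zeta)$ outside a compact set. Thus zero is a regular value of $\partial_\zeta\mathcal S$, and
$$\Sigma=\{(x,\partial_x\mathcal S):\partial_\zeta\mathcal S=0\}.$$
Let $\tilde{\mathsf Q}$ be $\mathbb Z^k$-periodic and equal to $\mathsf Q$ near $0$. On $T^n\times(\mathbb R/\lambda\mathbb Z)^k$, put
$$u_\lambda(x,\xi)=\mathcal S(x,\lambda\xi)-\mathsf Q(\lambda\xi)+\lambda^4\tilde{\mathsf Q}(\xi/\lambda).$$

Near $\xi=0$, its graph consists of the points $(x,\partial_x\mathcal S,\zeta/\lambda,\lambda\partial_\zeta\mathcal S)$. As $\lambda\to\infty$, it converges locally smoothly to $\Sigma\times i\mathbb R^k$. The rest of the graph lies at distance at least a constant times $\lambda$ and has polynomially bounded area. So the right side of (6.2) converges as well, and the case $\gamma=1$ gives local mass bounds.

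Pass to a limit of the flows of these graphs. It starts at $\Sigma\times i\mathbb R^k$, and it stays in $\{\xi=0\}$ by comparison with shrinking spheres. It therefore splits, and gives a flow $\mu_t$ in $X$ starting at $\Sigma$. The limit cycles contain the directions $i\mathbb R^k$, so they split too.

Inequality (6.1) descends to the factor $X$: test it with $\alpha$ wedged with a compactly supported volume form on $i\mathbb R^k$. Comparison with spheres also keeps $y$ bounded. So $T_t$ is continuous in the flat norm, and the flow agrees with the smooth one as before.

By a diagonal choice, the product flow is itself a limit of translators. Apply (6.2) with a function $\gamma$ that vanishes exactly on the range of the angle of $\Sigma\times i\mathbb R^k$. The oriented varifold limits of the translators then give the last condition of Definition 1.1. This proves part 1.

**Convergence.** We have $\int_0^\infty\!\int|H|^2\,d\mu_t\,dt<\infty$. So the time translates of the flow subconverge to stationary integral varifolds. The first variation formula for the field $y\cdot\partial_y$ gives
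$$\int|\nabla y|^2\,d\mu_t\le C\int|H|\,d\mu_t,\tag{6.3}$$
where $\nabla$ is the tangential gradient. The limits thus have horizontal tangent planes, and so they are finite sums of tori $\{y=\text{const}\}$. This proves part 2.

Suppose that $*\mathrm{Re}\,\Omega>-1$ on $\Sigma$. The oriented planes of the flow then stay away from the negatively oriented $\mathbb R^n$. On them, $1\le\cos\theta+C|\nabla y|^2$. Hence for almost every $t$,
$$\mu_t(X)\le T_t(\mathrm{Re}\,\Omega)+C\int|\nabla y|^2\,d\mu_t=\mathrm{Area}(\Sigma_\infty)+C\int|\nabla y|^2\,d\mu_t.$$
By (6.3) and monotonicity of the mass, $\mu_t(X)\to\mathrm{Area}(\Sigma_\infty)$. Every limit is thus a single torus with multiplicity one.

For $\alpha=y_l\,dx_1\wedge\dots\wedge dx_n$, the form $\alpha'$ is constant. So $T_t(\alpha)$ is constant by (6.1), and it vanishes because $\Sigma$ is exact. The limit torus is therefore $\Sigma_\infty$.

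Since the flow never vanishes, Brakke's regularity theorem [6], [14] shows that it is smooth for large $t$ and converges smoothly. $\square$

## 7 Other initial conditions

The Hamiltonian isotopy was used only to produce a generating function. The proof therefore also gives the following.

**Corollary A** *Theorem A holds in $T^*T^n$, with $\Sigma_\infty$ the zero section, for every closed connected embedded Lagrangian that has a generating function quadratic at infinity. If it is almost calibrated, then the flow stays almost calibrated, and $\mu_t=\|T_t\|$ for almost every $t$.*

The last assertion holds because an open half circle cannot contain the phases of both orientations of a plane.

For a graph over $T^2$, the angle $\arctan\lambda_1+\arctan\lambda_2$ always lies in $(-\pi,\pi)$. Thus no condition on the potential remains.

**Corollary B** *For every smooth function $u$ on a flat torus $T^2$, the graph of $du$ generates a Lagrangian Brakke flow that is smooth for large time and converges smoothly to the zero section.*

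We have not proved that the flow is unique, nor estimated its singular set. When the initial angle takes the value $\pi$, we have not excluded additional tori in the limit.
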